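\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\rr}{\mathfrak r}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}

\title{A sharp local limit theorem for random walks\\ on mated-CRT planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

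\begin{document}
\maketitle

\begin{abstract}
We prove a quenched local limit theorem for simple random walk on the mated-CRT map with parameter $\gamma\in(0,2)$. Almost surely, the transition density at time $t$ agrees up to an error $t^{-1-\alpha}$ with the heat kernel of Liouville Brownian motion run at a deterministic speed. For every $\theta<4/\gamma^2$ the estimate holds simultaneously for all pairs of vertices in a window of size $t^\theta$. This range is exact: the statement fails for every $\theta\ge4/\gamma^2$, even with error $o(1/t)$.

Berestycki and Gwynne proved weak convergence of the walk, in probability and with an implicit normalization of time. Our result gives pointwise, almost sure and quantitative convergence, and it shows that their normalization is asymptotically linear.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Random planar maps are discrete models of Liouville quantum gravity (LQG). Simple random walk on such a map is expected to approximate \textbf{Liouville Brownian motion} (LBM), the diffusion constructed in \cite{Ber15,GRV16}. This was first confirmed for the \textbf{mated-CRT maps}. Gwynne, Miller and Sheffield \cite{GMS21} proved that the walk converges to Brownian motion modulo time parametrization. Berestycki and Gwynne \cite{BG22} then proved that the parametrized walk converges to LBM. Their theorem gives weak convergence of the quenched law, in probability, with time normalized by a median exit time $m_\ep$. They show that $m_\ep\asymp\ep^{-1}$ and leave open whether $\ep m_\ep$ converges \cite[Remark 1.3]{BG22}. For individual transition probabilities, Gwynne and Miller \cite{GM21} proved an upper bound on the return probability which is sharp up to polylogarithmic factors.

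Other models have been treated recently. Holden \cite{Hol26} proved convergence modulo parametrization for tree-weighted maps. The preprints \cite{OAI26} give convergence of the stationary walk with a linear clock for tree-weighted and FK--Ising maps, and convergence of eigenvalues and heat traces for the latter. In the continuum, the Liouville heat kernel is studied in \cite{GRV14,MRVZ16,AK16,BW23,BK26}. We know of no earlier result which identifies the transition probabilities on a random planar map pointwise with this kernel.

Results of that kind are called local limit theorems. For supercritical percolation clusters one was proved by Barlow and Hambly \cite{BH09}. Dario and Gu \cite{DG21} proved a quantitative version whose error probabilities allow a union bound over any polynomial window of starting points. We prove a local limit theorem for mated-CRT maps and find that here the admissible windows have a finite critical exponent.

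\subsection{Setup}

\paragraph{Mated-CRT maps.} Fix $\gamma\in(0,2)$. Let $(\C,h,0,\infty)$ be a $\gamma$-quantum cone in the circle average embedding. Write $h_r(z)$ for its circle averages and $\mu=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma h_r(z)}dz$ for its area measure. Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$, parametrized by $\mu$-mass with $\eta(0)=0$.

The mated-CRT map has vertex set $\Z$, and the vertex $x$ corresponds to the \emph{cell} $H_x=\eta([x-1,x])$. Consecutive vertices are joined by one edge. Two other vertices are joined by an edge if their cells share a non-trivial arc of their left boundaries, and by an edge if they share such an arc of their right boundaries. By \cite{DMS21}, this is the triangulation obtained by mating the discretized trees encoded by two Brownian motions with correlation $-\cos(\pi\gamma^2/4)$; see \cite[Section 1.2]{GMS19}.

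\paragraph{The two heat kernels.} Let $X$ be simple random walk on the map, with quenched law $P_x$. The mean degree is $6$, so we define the discrete heat kernel by
\[
q_t(x,y)=\frac{6}{\deg y}\,P_x[X_{\lfloor t\rfloor}=y].
\]
Let $Z$ be LBM, the time change of standard planar Brownian motion with Revuz measure $\mu$, and let $\mathbf P_z$ be its quenched law. Let $p_t(z,w)$ be its transition density with respect to $\mu$. We use the version which is symmetric and satisfies the Chapman--Kolmogorov equations everywhere. By scaling, the law of $t\,p_t(0,0)$ does not depend on $t$ \cite{BK26}, so the natural size of both kernels is $1/t$.

\subsection{Main results}

\begin{thm}[Local limit theorem]\label{thm-llt}
There is a deterministic constant $\sigma=\sigma(\gamma)\in(0,\infty)$ with the following property. For each $\theta\in(0,4/\gamma^2)$ there is $\alpha>0$ such that a.s., for all large enough $t$,
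\[
\max_{|x|,|y|\le t^\theta}\ \sup_{z\in H_x,\ w\in H_y}\big|q_t(x,y)-p_{\sigma t/3}(z,w)\big|\le t^{-1-\alpha}.
\]
\end{thm}

The constant $\sigma$ is the effective conductivity of the map. At time $t$ the walk is spread over of order $t$ vertices, so the usual macroscopic regime is $\theta=1$. Since $4/\gamma^2>1$, the theorem covers this regime and much larger windows. The next result shows that it covers all the exponents for which a local limit theorem is true.

\begin{thm}[Sharpness]\label{thm-sharp}
Let $\theta\ge4/\gamma^2$ and let $\varsigma>0$ be arbitrary. Put
\[
\mathrm{Err}(t)=t\max_{|x|,|y|\le t^\theta}\big|q_t(x,y)-\mathbf P_{\eta(x)}[Z_{\varsigma t/3}\in H_y]\big|.
\]
Then a.s.\ $\limsup_{t\to\infty}\mathrm{Err}(t)>0$. If $\theta>4/\gamma^2$, the limsup is a.s.\ infinite.
\end{thm}

Since $\mu(H_y)=1$, the probability in this definition is the average of $p_{\varsigma t/3}(\eta(x),\cdot)$ over $H_y$. So for $\theta\ge4/\gamma^2$ even an averaged form of Theorem~\ref{thm-llt} fails. The obstruction comes from \emph{baby universes}, that is, large regions attached to the rest of the surface by a microscopic neck. Among $N$ vertices there are such regions of size $N^{\gamma^2/4}$, in agreement with the heuristic count of Jain and Mathur \cite{JM92}.

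To compare with \cite{BG22}, consider the map of \emph{mesh} $\ep$, whose cells are $\eta([x-\ep,x])$ for $x\in\ep\Z$. Let $m_\ep$ be the annealed median exit time of $\eta(X)$ from the ball of radius $1/2$, started from $0$. Let $m_0$ be the same median for $Z$. Theorems 1.2 and 1.4 of \cite{BG22} state that the quenched law of the embedded walk at times $m_\ep t$ converges in probability to that of $(Z_{m_0t})_{t\ge0}$, in the plane and in the disk.

\begin{cor}\label{cor-clock}
We have $\ep m_\ep\to3m_0/\sigma$ as $\ep\to0$. Hence, in the plane and in the disk, the walk sped up by the factor $3/(\sigma\ep)$ converges to $Z$. Moreover, $t\,q_t(0,0)$ converges in law to $(3/\sigma)p_1(0,0)$ as $t\to\infty$.
\end{cor}

\begin{remark}
By \cite{BK26}, the last limit has mean $6/(\pi\sigma(4-\gamma^2))$. We do not obtain a closed formula for $\sigma$, and we do not optimize $\alpha$. The local limit theorem itself is proved only for the whole-plane map.
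\end{remark}

\subsection{Outline}

The proof of Theorem~\ref{thm-llt} uses the a priori bounds listed in \textbf{Section~\ref{sec-prelim}}. It does not use the invariance principles of \cite{GMS21,BG22}.

The cells near a point are not a local function of the field and the curve, because the places where $\eta$ is cut depend on all the mass traced since time $0$. In \textbf{Section~\ref{sec-dec}} we show that this dependence is polynomially weak.

In \textbf{Section~\ref{sec-hom}} we construct $\sigma$ and prove a polynomial rate of homogenization. We follow the method of dual subadditive quantities of Armstrong and Smart \cite{AS16}, as presented in \cite[Chapter 2]{AKM19}. We also use an idea of Armstrong and Kuusi \cite[Section 4]{AK24}: the variance of these quantities is quadratic in the duality gap. A new feature is that passing to a smaller square changes the effective mesh by a random factor, so the induction on scales runs along a random walk.

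In \textbf{Section~\ref{sec-green}} we show that, for $\beta>\gamma^2/4$, homogenization holds in every ball containing $\ep^{-\beta}$ cells' worth of mass, and we deduce an estimate for the Green's function. This is the only place where the threshold enters. \textbf{Section~\ref{sec-heat}} passes from Green's functions to resolvents and then to heat kernels. \textbf{Section~\ref{sec-neck}} proves Theorem~\ref{thm-sharp}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $B_r(z)$ for open balls, $B_r=B_r(0)$, $\D=B_1$, and $|A|$ for Lebesgue measure. Squares are closed and parallel to the axes. A square $Q$ has center $z_Q$ and side $\ell_Q$, and $3Q$ is its concentric dilation. Positive constants $c,C$ may change from line to line, and depend only on $\gamma$ and on parameters that have been fixed. The symbol $O(u^\infty)$ means $O(u^p)$ for every $p$, as $u\to0$.

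An event holds \emph{with high probability} (w.h.p.) if its probability is $1-O(\ep^c)$. We write $X\lap Y$ if for each $\zeta>0$ it holds w.h.p.\ that $X\le\ep^{-\zeta}Y$, simultaneously for all objects under consideration.

Until Section~\ref{sec-neck} we work with mesh $\ep$ and write $H_x=\eta([x-\ep,x])$. For $A\subset\C$, let $V(A)$ be the set of vertices whose cells meet $A$. Define
\[
\cE_A(u,v)=\sum_{xy}(u(x)-u(y))(v(x)-v(y)),\qquad W(A)=\sum_{x\in V(A)}\deg(x)\diam(H_x)^2,
\]
where the first sum is over unoriented edges with both ends in $V(A)$. Put $\cE_A(v)=\cE_A(v,v)$ and $\cE=\cE_\C$. Adjacent cells intersect, so $\cE_A(\eta)\le2W(A)$. For a function on vertices, $\Delta v(x)=\sum_{y\sim x}(v(y)-v(x))$, and $\osc_Av$ is the oscillation of $v$ on $V(A)$.

We also view $v$ as a function on $\C$, by letting $v(z)$ be its value at any one cell containing $z$. Almost surely, the choice does not affect integrals against $\mu$, area, or length on a fixed line.

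\subsection{Background on LQG, SLE and the mated-CRT map}

We use the following facts from \cite{DMS21}. The law of the curve-decorated quantum cone is invariant under shifting the time of $\eta$, and under multiplying all areas by a constant. The curve-decorated surfaces traced in disjoint time intervals are independent. Also,
\begin{equation}\label{eq-conn}
V(K)\text{ induces a connected subgraph whenever $K$ is compact and connected.}
\end{equation}
Indeed, it suffices to treat $K=\{z\}$. Any two times at which $\eta$ visits $z$ are linked by a chain of identifications in the two trees, and identified times lie in equal or adjacent cells.

Let $h^0$ be a whole-plane Gaussian free field (GFF) with $h^0_1(0)=0$. We may couple the fields so that $h=h^0-\gamma\log|\cdot|$ on $\D$, and $h$ has the usual domain Markov property in $\D$. The $\mu_{h^0}$-mass of a ball in $\D$ has finite moments of all orders less than $4/\gamma^2$. Each negative moment is bounded by a power of the radius \cite{RV14}.

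We also use the following known estimates.
\begin{enumerate}
\item[(K1)] W.h.p., all cells meeting $B_{1/2}$ have diameter at most $\ep^c$. They satisfy $\deg x\lap1$ and $\diam(H_x)^2\lap|H_x|$. See \cite[Lemma 2.4 and proof of Lemma 5.7]{BG22} and \cite[Lemma 2.6]{GMS19}.
\item[(K2)] For fixed $\kappa>0$, w.h.p.\ $r^9\le\mu(B_r(z))\le r^c$ for all $z\in B_{1/2}$ and $r\le\ep^\kappa$ \cite[Lemma A.1]{BG22}. Splitting at distance $\ep^C$ from $z$, we deduce that for all Borel $A\subset B_{1/2}$ and $j=1,2$,
\begin{equation}\label{eq-log}
\int_A\big(1+|\log|z-u||\big)^j\mu(du)\le C|\log\ep|^j(\mu(A)+\ep).
\end{equation}
\item[(K3)] For each square $Q\subset B_{1/2}$, we have $\PP[W(Q)>C|Q|+\ep^c]\le C\ep^c$ \cite[Lemma 3.1]{GMS19}.
\item[(K4)] Let $\mathrm{gr}_A(x,y)$ be the expected number of visits to $y$ by the walk from $x$ before it leaves $V(A)$, divided by $\deg y$. Then $\mathrm{gr}_{B_{1/2}}\lap1$. W.h.p., $\mathrm{gr}_{B_r(\eta(x))}(x,y)\ge1$ whenever $\eta(x)\in B_{1/4}$, $\ep^c\le r\le1/8$ and $y\in V(B_{cr}(\eta(x)))$. See \cite[Lemmas 4.4 and 5.6]{BG22}.
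\item[(K5)] Given $K\le1/\ep$, split $\ep\Z$ into blocks of $K$ consecutive vertices. Each block contained in $V(B_{1/2})$ satisfies $|\sum_x\deg x-6K|\lap\sqrt K$. This follows from Euler's formula and \cite[Lemma A.8]{BG22}; see Step 2 of the proof of Lemma A.5 there.
\item[(K6)] Fix $\zeta>0$. Except with probability $O(u^\infty)$, every segment of $\eta$ in $\D$ of diameter at least $1/8$ contains a ball of radius $u^\zeta$ \cite[Proposition 3.4 and Remark 3.9]{GHM20}.
\item[(K7)] Modulo parametrization, $\eta$ is a function of a whole-plane GFF $h^{\rm IG}$, defined modulo integer multiples of a fixed constant. Its law is invariant under translations, rotations and dilations. The unordered set of its excursions in an open set is determined by $h^{\rm IG}$ on any neighborhood of the closure of that set \cite[Lemma 2.4]{GMS19}.
\end{enumerate}

\subsection{Two deterministic estimates}

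The next two lemmas are standard consequences of \eqref{eq-conn}.

\begin{lem}[Length--area inequality]\label{lem-la}
Let $f$ be $1$-Lipschitz, and let $K_s\subset A\cap\{f=s\}$ be compact and connected for each $s$ in an interval. Then $\int\osc_{K_s}v\,ds\le(W(A)\cE_A(v))^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{eq-conn}, $\osc_{K_s}v$ is at most the sum of $|v(x)-v(y)|$ over edges within $V(K_s)$. An edge $xy$ appears for a set of $s$ of measure at most $\diam H_x$. Now apply Cauchy--Schwarz.
\end{proof}

\begin{lem}\label{lem-holder}
Suppose that for all $R\in[R_1,R_2]$ the cells meeting $B_R(z)$ have diameter at most $R/100$, and $W(B_R(z))\le C_0R^2$. Let $v$ be harmonic at each vertex of $V(B_{R_2}(z))$. Then, with constants depending only on $C_0$:
\begin{enumerate}
\item[(i)] $\cE_{B_R(z)}(v)\le C(\osc_{B_{4R}(z)}v)^2$ if $4R\in[R_1,R_2]$;
\item[(ii)] $\osc_{B_{R_1}(z)}v\le C(R_1/R_2)^c\,\cE_{B_{R_2}(z)}(v)^{1/2}$ if $R_2\ge8R_1$.
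\end{enumerate}
\end{lem}

\begin{proof}
Take $z=0$, and subtract a constant so that $v$ vanishes somewhere on $V(B_{4R})$. Let $\chi$ be a $1/R$-Lipschitz cutoff equal to $1$ on $B_{2R}$ and to $0$ off $B_{3R}$, evaluated at the points $\eta(x)$. Harmonicity gives $\cE(\chi v)=\sum_{xy}v(x)v(y)(\chi(x)-\chi(y))^2$, which implies (i).

By the maximum principle, $\osc_{B_{4R}}v\le\osc_{\partial B_s}v$ for $5R<s<8R$. So Lemma~\ref{lem-la} gives
\[
(\osc_{B_{4R}}v)^2\le C\big(\cE_{B_{8R}}(v)-\cE_{B_R}(v)\big).
\]
Together with (i) this yields $\cE_{B_R}(v)\le(1-c)\cE_{B_{8R}}(v)$. Iterating and using the last display once more gives (ii).
\end{proof}

\section{Approximate independence}\label{sec-dec}

We consider two settings. In the \emph{cone setting}, $h$ is as above and $o=0$. In the \emph{flat setting}, $h=h^0$ and $o=2$. In both, $\eta$ is parametrized by $\mu_h$-mass with $\eta(0)=o$, and is cut into cells at the times in $\ep\Z$.

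For a square $Q$, write $B^j_Q=B_{j\ell_Q}(z_Q)$. We always assume $B^4_Q\subset\D$. The \emph{effective mesh} of $Q$ is
\[
e(Q)=\ep\,(4\ell_Q)^{-2-\gamma^2/2}\exp\big(-\gamma h_{4\ell_Q}(z_Q)\big).
\]
This is the mass of a cell after we map $B^4_Q$ to $\D$ by a translation and dilation and subtract the circle average from the field. The \emph{picture} $\cP(Q)$ is the image under this map of the set of cells contained in $\overline{B^1_Q}$, viewed as oriented curves modulo parametrization. It determines the edges between these cells.

A \emph{strand} is an excursion of $\eta$ in $B^2_Q$ which hits $\overline{B^1_Q}$. Its \emph{core} is the part between its first and last visits to $\overline{B^1_Q}$. Its \emph{phase} is the starting time of the core, divided by $\ep$ and reduced modulo $1$. The picture is a function of the cores, the restriction of $\mu$ to them, and the phases. Let $\widetilde\cP(Q)$ be the same function evaluated at independent uniform phases. By (K7), it is determined by these phases and by $h$ and $h^{\rm IG}$ on $B^3_Q$.

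Let $S_0$ be the square of side $1/4$ centered at $0$, so that $e(S_0)=\ep$. Let $\mathsf P_\ep$ be the law of $\widetilde\cP(S_0)$ in the flat setting. The field $(h^0-h^0_r(z))|_{B_r(z)}$ is independent of all averages of $h^0$ over circles enclosing $B_r(z)$. So, by scaling,
\begin{equation}\label{eq-exact}
\text{in the flat setting, the conditional law of $\widetilde\cP(Q)$ given $e(Q)$ is $\mathsf P_{e(Q)}$.}
\end{equation}

\begin{lem}\label{lem-cross}
For each $p$ there is $\zeta\in(0,1/10)$ such that the following holds outside an event of probability $O(u^p)$, uniformly in $Q$ and $\ep$. If $e(Q)\le u$, then every crossing of $B^2_Q\setminus B^1_Q$ by $\eta$ contains a ball of radius $u^\zeta\ell_Q$, and the concentric half of any such ball has mass at least $u^{-1/2}\ep$. In particular, every cell meeting $Q$ is then contained in $B^2_Q$.
\end{lem}

\begin{proof}
The ball exists by (K6). Its concentric half contains one of $O(u^{-2\zeta})$ deterministic balls of radius $u^\zeta\ell_Q/4$. On $B^2_Q$ we have $h-h_{4\ell_Q}(z_Q)\ge h^0-h^0_{4\ell_Q}(z_Q)-C$. So each deterministic ball has mass at least $c\ep Y/e(Q)$, where $Y$ has the law of the $\mu_{h^0}$-mass of a ball of radius $u^\zeta/16$ in $\D$. Negative moments give $\PP[Y<Cu^{1/2}]\le C_qu^{q/2-C_q\zeta}$ for each $q>0$. Take $q=4p$ and then $\zeta$ small.
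\end{proof}

Fix $k$ and squares $Q_1,\dots,Q_k$. Write $\cP$, $\widetilde\cP$ and $e$ for the corresponding $k$-tuples, and let $E_u=\{\max_ie(Q_i)\le u\}$.

\begin{lem}\label{lem-phase}
Suppose the balls $B^4_{Q_i}$ are disjoint and do not contain $o$. Then for every measurable set $A$,
\begin{equation}\label{eq-dom}
\PP[(\cP,e)\in A,\,E_u]\le(1+Cu^c)\,\PP[(\widetilde\cP,e)\in A,\,E_u]+O(u^\infty).
\end{equation}
The constants depend only on $k$ and $\gamma$.
\end{lem}

\begin{proof}
Fix $p$, take $\zeta$ from Lemma~\ref{lem-cross}, and condition on $\eta$ modulo parametrization. Each strand crosses the annulus just before and just after its core. In whichever of these two crossings is nearer to time $0$, choose a ball $U_j$ as in Lemma~\ref{lem-cross}. The balls $U_j$ are disjoint from each other and from the cores, and there are at most $Cu^{-2\zeta}$ of them.

Let $f_j\ge0$ be a rescaled copy of a fixed smooth bump function, supported in $U_j$, with unit Dirichlet norm and with $f_j\ge c$ on the concentric half of $U_j$. Write $h=h^\perp+\sum_j\xi_jf_j$, where the $\xi_j$ are independent standard Gaussians, independent of $h^\perp$. Condition also on $h^\perp$. This fixes $e$ and the restriction of $\mu$ to the cores.

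Order the strands on each side of time $0$ by their distance from it. Up to sign, the $j$th phase is
\[
\phi_j(\xi_j):=\ep^{-1}\int_{U_j}e^{\gamma\xi_jf_j}\,d\mu_{h^\perp}
\]
plus a function of the earlier $\xi_i$, modulo $1$. By Lemma~\ref{lem-cross}, on $E_u$ we have $\phi_j'(\xi_j)\ge cu^{-1/2}$ for all $j$, except with probability $O(u^p)$.

The function $\phi_j$ is convex and increasing, so this condition restricts $\xi_j$ to a half-line. On that half-line, the sub-probability density $\varphi$ of $\phi_j(\xi_j)$ is the Gaussian density times $1/\phi_j'$, composed with $\phi_j^{-1}$. The first factor is unimodal and the second is monotone, so $\varphi$ has total variation at most $Cu^{1/2}$. Hence $\sum_{m\in\Z}\varphi(x+m)\le1+Cu^{1/2}$ for all $x$.

Integrating in the chosen order, we find that on the good event the phases have joint density at most $(1+Cu^{1/2})^{Cu^{-2\zeta}}\le1+Cu^{1/4}$.
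\end{proof}

\begin{lem}\label{lem-ind}
Suppose that $u$ is small and the balls $B^{1/u}_{Q_i}$ are disjoint and contained in $\D\setminus\{o\}$. Then \eqref{eq-dom} remains true if $\widetilde\cP$ is replaced by a $k$-tuple whose entries, given $e$, are independent with laws $\mathsf P_{e(Q_i)}$.
\end{lem}

\begin{proof}
Condition on $h$ and $h^{\rm IG}$ outside these balls. In each ball, each field is an independent zero-boundary GFF plus a harmonic function $\mathfrak h$. The average of the zero-boundary field over $\partial B^4_{Q_i}$ is independent of the \emph{recentered field} on $B^4_{Q_i}$, by which we mean the field minus this average.

Except with probability $O(u^\infty)$, we have $|\nabla\mathfrak h|\le u^{1/2}/\ell_{Q_i}$ on $B^8_{Q_i}$. Then $\mathfrak h-\mathfrak h(z_{Q_i})$ agrees on $B^4_{Q_i}$ with a function supported in $B^8_{Q_i}$ of Dirichlet norm $O(u^{1/2})$. By the Cameron--Martin formula, adding or removing it changes the law of the recentered field by a density which is at most $1+u^{1/4}$ outside an event of probability $O(u^\infty)$.

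We remove these harmonic parts and add independent copies of the harmonic part of a whole-plane GFF. The recentered fields then become independent recentered whole-plane fields, independent of $e$ and of the circle averages of $h^{\rm IG}$. Under our conditioning, those circle averages are independent Gaussians of variance $\log(1/(4u))$. Their reductions modulo the constant in (K7) therefore have density $1+O(u^c)$ with respect to the uniform law. Combine these comparisons with Lemma~\ref{lem-phase}.
\end{proof}

When $\PP[E_u]\ge1-Cu^c$, the inequality \eqref{eq-dom} implies that the two laws are within $Cu^c$ in total variation.

\section{The effective conductivity}\label{sec-hom}

A cell is \emph{interior} to $Q$ if it is contained in the interior of $Q$. Every other cell of $V(Q)$ meets $\partial Q$. Let $\cH(Q)$ be the space of functions on $V(Q)$ which are harmonic at the interior cells, modulo constants, with inner product $\cE_Q$. The \emph{flux} and the \emph{gradient} of a function $v$ in $Q$ are the vectors
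\[
F_Q(v)=\cE_Q(v,\eta),\qquad G_Q(v)=\int_{\partial Q}v\,\mathbf n\,|dz|,
\]
where $\eta$ is viewed as $\mathbb R^2$-valued and $\mathbf n$ is the outer normal. By Cauchy--Schwarz and Lemma~\ref{lem-la},
\begin{equation}\label{eq-crude}
|F_Q(v)|+|G_Q(v)|\le C(W(Q)\cE_Q(v))^{1/2}.
\end{equation}
The same definitions and bound apply to rectangles.

Let $\Lambda$ be a large constant, fixed in Lemma~\ref{lem-reg}. For $s\le1/100$, we call $Q$ \emph{$s$-regular} if the following hold:
\begin{itemize}
\item each cell meeting $B^{0.9}_Q$ has diameter at most $s\ell_Q$;
\item $W(Q')\le\Lambda|Q'|$ for each square $Q'\subset Q$ of side at least $s\ell_Q$;
\item \eqref{eq-conn} holds for subsets of $Q$.
\end{itemize}
Given $\sigma$, we call $Q$ \emph{$s$-good} if in addition
\[
|F_Q(v)-\sigma G_Q(v)|\le s\,\ell_Q\,\cE_Q(v)^{1/2}\qquad\text{for all }v\in\cH(Q).
\]
Both properties are determined by $\cP(Q)$. Note in particular that the first condition says that the cells of the picture with diameter at most $s\ell_Q$ cover $B^{0.9}_Q$.

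\begin{prop}\label{prop-hom}
There are $\sigma\in(0,\infty)$ and $c,C>0$ such that $\mathsf P_\ep[S_0\text{ is $\ep^c$-good}]\ge1-C\ep^c$.
\end{prop}

We begin with regularity.

\begin{lem}\label{lem-reg}
There are $\Lambda,c_0>0$ such that $\mathsf P_\ep[S_0\text{ is $\ep^{c_0}$-regular}]\ge1-C\ep^c$.
\end{lem}

\begin{proof}
In the cone setting, let $S$ have center $1/4$ and side $1/100$. By (K1), (K3) and a union bound over a grid, $S$ is w.h.p.\ $\ep^{c_0}$-regular if $\Lambda$ is large and $c_0$ is small. By Lemma~\ref{lem-phase} the same is true for $\widetilde\cP(S)$.

This picture is built in the same way as a sample from $\mathsf P_\ep$, with $h^0|_{B_{1/2}}$ replaced by $h^0+N+f$. Here $N$ is an independent non-degenerate Gaussian, $f$ is a smooth function, and neither depends on $\ep$. There is some value of $N$ in $[-1,1]$ given which the failure probability is $O(\ep^c)$. Remove the shift $N+f$ by Cameron--Martin and Cauchy--Schwarz.
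\end{proof}

\subsection{Subadditive quantities}

View the components $F^i_Q$, $G^i_Q$ as linear functionals on $\cH(Q)$, and use the dual inner product. For a fixed $\varsigma>0$, define two $2\times2$ matrices and a number by
\[
a_{ij}(Q)=\frac{\langle F^i_Q,F^j_Q\rangle}{|Q|},\qquad b_{ij}(Q)=\frac{\langle G^i_Q,G^j_Q\rangle}{|Q|},\qquad J(Q)=\sum_{i=1}^2\frac{\|F^i_Q-\varsigma G^i_Q\|^2}{|Q|}.
\]
We set all three to zero unless $Q$ is $1/100$-regular. By \eqref{eq-crude}, they are bounded functions of $\cP(Q)$.

The functional $F^i_Q$ is represented by the element of $\cH(Q)$ which equals the $i$th coordinate of $\eta$ on $V(\partial Q)$. So if $Q$ is $s$-regular, then $\langle F^i_Q,G^j_Q\rangle=|Q|(\delta_{ij}+O(s))$. Therefore, for unit vectors $p$,
\begin{equation}\label{eq-dual}
(p\cdot ap)(p\cdot bp)\ge1-Cs,\qquad J=\tr a+\varsigma^2\tr b-4\varsigma+O(s).
\end{equation}

Let $S$ be $s$-regular with $s$ small, and let $2\le n\le s^{-1/8}$. Cut $S$ into $n^2$ equal squares and remove a frame of width $s\ell_S$ from each. Call the resulting family $\cQ_n$, and write $\avg$ for the average over it. Its members are $2ns$-regular, and no cell meets two of them. In the next two lemmas we normalize $\ell_S=1$.

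\begin{lem}\label{lem-sub}
Let $\Phi$ be a linear combination of components of $F$ and $G$ with bounded coefficients. Let $v\in\cH(S)$ represent $\Phi_S$, and let $v_Q\in\cH(Q)$ represent $\Phi_Q$. Then
\begin{equation}\label{eq-defect}
\sum_{Q\in\cQ_n}\cE_Q(v-v_Q)\le\sum_{Q\in\cQ_n}\|\Phi_Q\|^2-\|\Phi_S\|^2+Cs^{1/4}.
\end{equation}
In particular $a(S)\le\avg a(Q)+Cs^{1/4}I$, and likewise for $b$ and $J$.
\end{lem}

\begin{proof}
Let $A$ be the closure of the union of the frames. It is tiled by $O(n^2)$ rectangles $R$, each with $W(R)\le Cs$. We have $G_S-\sum G_Q=\sum G_R$. Also, an edge counted in $\cE_S$ but in no $\cE_Q$ has both ends in $V(A)$. Hence
\begin{equation}\label{eq-add}
\Big|\Phi_S(u)-\sum_Q\Phi_Q(u)\Big|\le Cn^2s^{1/2}\cE_S(u)^{1/2}\le Cs^{1/4}\cE_S(u)^{1/2}
\end{equation}
for every $u$. The left side of \eqref{eq-defect} equals $\sum\cE_Q(v)-2\sum\Phi_Q(v)+\sum\|\Phi_Q\|^2$. Now use \eqref{eq-add} and $\sum\cE_Q(v)\le\cE_S(v)=\Phi_S(v)=\|\Phi_S\|^2\le C$.
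\end{proof}

\begin{lem}\label{lem-key}
Let $S'$ be the square concentric with $S$ of side $1/8$. There are $n\in16\mathbb N$ and $C$ such that, for all small $s$,
\[
n^{-2}\sum_{Q\in\cQ_n,\,Q\subset S'}J(Q)\le\frac{J(S)}{128}+C\big(\avg J(Q)-J(S)\big)+C\sum_{Q\in\cQ_n}|I-\varsigma b(Q)|^2+Cs^{1/4}.
\]
\end{lem}

\begin{proof}
Let $v\in\cH(S)$. By Lemma~\ref{lem-holder}(ii), its oscillation on $B_{2/n}(z)$ is at most $Cn^{-c}\cE_S(v)^{1/2}$ for each $z\in\frac34S$.

Take two points $z,z'$ of the $1/n$-grid in $\frac34S$ on a horizontal line, and let $R$ be a rectangle of height $1/n$ with side $[z,z']$. Then $|v(z')-v(z)|\le n|G_R(v)|+Cn^{-c}\cE_S(v)^{1/2}$. As in \eqref{eq-add}, $G_R(v)$ is within $Cs^{1/4}\cE_S(v)^{1/2}$ of $\sum_{Q\subset R}G_Q(v)$. The same applies to vertical lines, so
\[
\osc_{\frac34S}v\le C(n^{-c}+ns^{1/4})\cE_S(v)^{1/2}+Cn\sum_Q|G_Q(v)|.
\]
Apply Lemma~\ref{lem-holder}(i) with radius $0.09$. If $n$ is fixed large enough and $s$ is small, we get
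\begin{equation}\label{eq-cacc}
\cE_{S'}(v)\le\tfrac1{256}\cE_S(v)+C\sum_Q|G_Q(v)|^2.
\end{equation}

Now let $v$ and $v_Q$ be as in Lemma~\ref{lem-sub} for $\Phi=F^i-\varsigma G^i$. Since $G^j_Q(v_Q)=|Q|(\delta_{ij}-\varsigma b_{ij}(Q)+O(s))$, the bound \eqref{eq-crude} gives
\[
|G_Q(v)|^2\le C\big(|I-\varsigma b(Q)|^2+\cE_Q(v-v_Q)+s\big).
\]
Also $\sum_{Q\subset S'}\cE_Q(v_Q)\le2\cE_{S'}(v)+2\sum_Q\cE_Q(v-v_Q)$. Insert \eqref{eq-cacc} and \eqref{eq-defect}, and sum over $i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-hom}}

We work in the flat setting with $S=S_0$ and $s=\ep^{c_0}$. In this subsection $t=\log\ep^{-1}$. The law $\mathsf P_\ep$ is invariant under rotation by a right angle, so the means of $a(S_0)$ and $b(S_0)$ under it are scalar matrices $\bar a(t)I$ and $\bar b(t)I$. Let $\bar J(t)$ be the mean of $J(S_0)$. These are bounded functions of $t\in\mathbb R$. By Lemma~\ref{lem-phase}, the law of $\cP(S_0)$ is within $Ce^{-ct}$ of $\mathsf P_\ep$.

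\medskip\noindent\textit{Step 1: approximate monotonicity.} Let $\xi_n$ be Gaussian with mean $(2+\gamma^2/2)\log n$ and variance $\gamma^2\log n$. For fixed $n$ and $Q\in\cQ_n$, the law of $\log(e(Q)/\ep)$ is within $O(s)$ of that of $\xi_n$ in total variation. By Lemma~\ref{lem-phase} and \eqref{eq-exact}, the law of $\cP(Q)$ is thus within $Ce^{-ct}$ of the mixture of the laws $\mathsf P_{\exp(\xi_n-t)}$. So Lemmas~\ref{lem-reg} and~\ref{lem-sub} give
\begin{equation}\label{eq-subh}
f(t)\le\EE f(t-\xi_2)+Ce^{-ct},\qquad f\in\{\bar a,\bar b,\bar J\}.
\end{equation}

Run a random walk with steps distributed as $-\xi_2$ from $t$ until it first falls below a level $T\in[0,t]$. Its expected number of visits to any unit interval is bounded, so the errors in \eqref{eq-subh} add up to at most $Ce^{-cT}$ in expectation. The ladder heights have a density and an exponential moment. By the renewal theorem \cite[Section VII.2]{Asm03}, the law of the overshoot is therefore within $Ce^{-c(t-T)}$ in total variation of the law of a fixed variable $O\ge0$ with an exponential tail. Put $\hat f(T)=\EE f(T-O)$. Optional stopping gives
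\begin{equation}\label{eq-mono}
f(t)\le\hat f(T)+Ce^{-cT}+Ce^{-c(t-T)}.
\end{equation}
Let $f_\infty=\limsup_{t\to\infty}f(t)$. Clearly $\limsup\hat f\le f_\infty$, so \eqref{eq-mono} implies
\begin{equation}\label{eq-lim}
\hat f(T)\ge f_\infty-Ce^{-cT},\qquad\lim_{T\to\infty}\hat f(T)=f_\infty.
\end{equation}
We write $\hat a$, $a_\infty$ for these objects when $f=\bar a$, and similarly for $\bar b$ and $\bar J$.

\medskip\noindent\textit{Step 2: one-sided concentration.} We claim that with probability $1-Ce^{-ct}$,
\begin{equation}\label{eq-conc}
a(S_0)\le\big(\hat a(2t/3)+Ce^{-ct}\big)I,\qquad b(S_0)\le\big(\hat b(2t/3)+Ce^{-ct}\big)I.
\end{equation}
Take $n=\lfloor e^{\kappa t}\rfloor$ with $\kappa$ small, and put $t_Q=\log e(Q)^{-1}$. By Gaussian tails and a union bound, w.h.p.\ $t_Q\ge3t/4$ for all $Q\in\cQ_n$.

The matrices $Y_Q=a(Q)-\bar a(t_Q)I$ are bounded. Lemma~\ref{lem-ind}, with $k=2$ and $u=n^{-1/2}$, gives $|\EE[Y_QY_{Q'}]|\le Cn^{-c}$ when the centers are at distance at least $n^{-1/2}$. The remaining pairs form a fraction $O(1/n)$. So $\EE|\avg Y_Q|^2\le Cn^{-c}$. The claim for $a$ now follows from Chebyshev's inequality, Lemma~\ref{lem-sub} and \eqref{eq-mono}. The proof for $b$ is the same.

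\medskip\noindent\textit{Step 3: the constant $\sigma$.} Since $a$ is bounded, \eqref{eq-dual} shows that $b_\infty>0$. Define $\sigma=1/b_\infty$, and from now on take $\varsigma=\sigma$. Let $\Gamma(t)$ be the mean of $|b(S_0)-b_\infty I|^2$ under $\mathsf P_\ep$.

By \eqref{eq-lim} and \eqref{eq-conc}, the matrix $(b_\infty+o(1))I-b(S_0)$ is non-negative with probability $1-o(1)$. On this event its norm is at most its trace. Hence $\Gamma(t)\le C(b_\infty-\bar b(t))+o(1)$, and so $\hat\Gamma(t)\to0$.

The square $S'$ contains a fraction $1/64$ of the squares in Lemma~\ref{lem-key}. Taking expectations there and rearranging gives, for the fixed $n$ of that lemma,
\begin{equation}\label{eq-contr}
\bar J(t)\le(1-c)\,\EE\bar J(t-\xi_n)+C\,\EE\Gamma(t-\xi_n)+C(1\wedge e^{-ct}).
\end{equation}
Replace $t$ by $t-O$, take expectations, and let $t\to\infty$. We get $J_\infty\le(1-c)J_\infty$, so $\bar J(t)\to0$. By \eqref{eq-dual} and \eqref{eq-lim}, it follows that $a_\infty=\sigma$.

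\medskip\noindent\textit{Step 4: the rate.} Let $J^*(T)=\sup_{t\ge T}\bar J(t)$. By \eqref{eq-dual},
\[
(\hat a(T)-\sigma)+\sigma^2(\hat b(T)-\sigma^{-1})=\tfrac12\hat J(T)+O(e^{-cT}).
\]
By \eqref{eq-lim}, both terms on the left are at least $-Ce^{-cT}$. So both are $O(\hat J(T)+e^{-cT})$.

Thus \eqref{eq-conc} gives $a\le(\sigma+d)I$ and $b\le(\sigma^{-1}+d)I$, where $d=C\hat J(2t/3)+Ce^{-ct}$. The first of these bounds and \eqref{eq-dual} give $b\ge(\sigma^{-1}-Cd)I$. Therefore
\[
\Gamma(t)\le Cd^2+Ce^{-ct}\le CJ^*(0.6\,t)^2+Ce^{-ct}.
\]
Iterate \eqref{eq-contr} $\lfloor\kappa t\rfloor$ times. If $\kappa$ is small, the corresponding random walk stays above $0.9\,t$ with probability $1-Ce^{-ct}$. We obtain constants $c_1,C_1>0$ with
\[
J^*(t)\le C_1J^*(t/2)^2+C_1e^{-c_1t}.
\]
Choose $T$ so large that $J^*(T)\le(2eC_1)^{-1}$ and $C_1e^{-c_1t}\le(4C_1)^{-1}e^{-t/T}$ for all $t\ge T$. By induction, $J^*(2^jT)\le(2C_1)^{-1}e^{-2^j}$. So $\bar J(t)\le Ce^{-ct}$. Markov's inequality and Lemma~\ref{lem-reg} complete the proof. \qed

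\section{The Green's function}\label{sec-green}

We return to the cone. Fix $\beta\in(\gamma^2/4,1)$ and put
\[
\delta=\ep^{1-\beta},\qquad\rr(z)=\sup\{r:\mu(B_r(z))\le\delta\}.
\]
The function $\rr$ is $1$-Lipschitz. By (K2), w.h.p.\ $\ep^C\le\rr\le\ep^c$ on $B_{1/2}$.

\subsection{Homogenization in all balls of large mass}

\begin{prop}\label{prop-weak}
There is $\alpha>0$ such that w.h.p.\ the following holds for all $z\in B_{1/32}$ and all $R\in[\ep^\alpha\rr(z),1/32]$.
\begin{enumerate}
\item[(a)] Cells meeting $B_R(z)$ have diameter at most $\ep^\alpha R$, and $W(B_R(z))\le CR^2$.
\item[(b)] Let $\psi\in C^2_c(B_R(z))$ satisfy $R|\nabla\psi|+R^2|\nabla^2\psi|\le1$. Then for every finitely supported $v$,
\[
\Big|\cE(\psi\circ\eta,v)+\sigma\int v\,\Delta\psi\,dz\Big|\le\ep^\alpha\Big(\cE(v)^{1/2}+\sum_x|\Delta v(x)|\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Call a dyadic square $S$ \emph{heavy} if it meets $B_{1/32}$, has side $\ell\le1/16$, and satisfies $\mu(3S)\ge\delta$. By (K2) we need only consider $\ell\ge\ep^C$, so there are polynomially many candidates.

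\medskip\noindent\textit{Step 1: heavy squares have small effective mesh.} We show that for some $\kappa>0$, w.h.p.\ every heavy $S$ has $e(S)\le\ep^{2\kappa}$. Write $\mu(3S)=m(S)Y_S$, where $m(S)=\ep/e(S)$. We must exclude that $m(S)Y_S\ge\delta$ while $m(S)\le\ep^{1-2\kappa}$.

There are $O(|\log\ep|)$ candidates with $|z_S|<8\ell$. For these, $Y_S$ has a bounded moment of some positive order, so w.h.p.\ $Y_S<\ep^{2\kappa-\beta}$ for all of them.

Let $m_R=R^{2+\gamma^2/2}e^{\gamma h_R(0)}$. As a function of $\log R^{-1}$, this is the exponential of a Brownian motion with negative drift. So w.h.p.\ $\sup_{R\le1}m_R\le\ep^{-\kappa}$.

Now suppose $|z_S|\ge8\ell$, and take $R=2|z_S|$. The ratio $m(S)/m_R$ is independent of $m_R$ and has mean at most $C(\ell/R)^2$. Also, $Y_S$ is bounded by a variable which is independent of $(m(S),m_R)$ and has the law of $C\mu_{h^0}(3S_0)$. Since $\beta>\gamma^2/4$, we can fix $q\in(1/\beta,4/\gamma^2)$. By Markov's inequality,
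\begin{align*}
\PP\big[m(S)Y_S\ge\delta,\ m(S)\le\ep^{1-2\kappa},\ m_R\le\ep^{-\kappa}\big]
&\le C\delta^{-q}\ep^{(1-2\kappa)(q-1)}\,\EE[m(S);\,m_R\le\ep^{-\kappa}]\\
&\le C\ep^{q\beta-1-(2q-1)\kappa}(\ell/R)^2.
\end{align*}
The sum of $(\ell/R)^2$ over the candidates is $O(|\log\ep|^2)$. As $q\beta>1$, any small $\kappa$ works.

\medskip\noindent\textit{Step 2: most subsquares are good.} Let $\alpha$ be small, and let $r\asymp\ep^{8\alpha}$ be a power of $2$. For each candidate $S$, cut $3S$ into $9r^{-2}$ squares $Q$ of side $r\ell$.

The variable $\log(e(Q)/e(S))$ is Gaussian, with mean and variance $O(\alpha|\log\ep|)$. So it exceeds $\kappa|\log\ep|$ with probability at most $\ep^{c\kappa^2/\alpha}$. For small $\alpha$, a union bound shows that w.h.p.\ $e(Q)\le\ep^\kappa$ for all subsquares of all heavy squares. By Lemma~\ref{lem-cross}, w.h.p.\ the cells meeting such a $Q$ lie in $B^2_Q$. Hence each cell meets a bounded number of the subsquares of a given $S$, and $W(Q)\lap|Q|$ by (K1).

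Call $Q$ \emph{bad} if it is not $r$-good. Consider $k$ subsquares whose centers are at distance at least $2\sqrt r\,\ell$ from each other and from $0$. Apply Lemma~\ref{lem-ind} with $u=\sqrt r$, and then Proposition~\ref{prop-hom}. The probability that all $k$ are bad and have $e(Q)\le\ep^\kappa$ is at most $C_k\ep^{c\kappa k}+O(\ep^\infty)$, where $c$ does not depend on $k$ or $\alpha$.

There are at most $(9r^{-2})^k$ such tuples for each $S$. Choose $\alpha$ with $16\alpha\le c\kappa/2$, and then choose $k$ large enough for a union bound over $S$. We conclude that w.h.p., for each heavy $S$, the bad subsquares are covered by $k$ balls of radius $3\sqrt r\,\ell$. So they have total area at most $Cr\ell^2$.

\medskip\noindent\textit{Step 3: summing over subsquares.} Given $z$ and $R$, choose a dyadic square $S\ni z$ with side $\ell\in[2(R\vee\rr(z)),4(R\vee\rr(z)))$. It is heavy, $B_{2R}(z)\subset3S$, and $\ell/R\le4\ep^{-\alpha}$. Part (a) follows at once from Step 2.

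For (b), let $\vartheta_Q=\sqrt r$ if $Q$ is $r$-good and $\vartheta_Q=1$ if $Q$ is bad. Then $\sum_Q\vartheta_Q^2|Q|\le Cr\ell^2$ and $W(\partial Q)\lap\vartheta_Q^2|Q|$. Each edge contributing to $\cE(\psi\circ\eta,v)$ is counted in some $\cE_Q$. If it is counted in more than one, then for each such $Q$ both its ends lie in $V(\partial Q)$. By this and Taylor's formula,
\begin{equation}\label{eq-sum}
\Big|\cE(\psi\circ\eta,v)-\sum_Q\nabla\psi(z_Q)\cdot F_Q(v)\Big|\lap\frac1R\sum_Q\Big(\vartheta_Q+\frac{r\ell}R\Big)\big(|Q|\,\cE_Q(v)\big)^{1/2}.
\end{equation}

Next let $\psi_Q(u)=\psi(u)-\nabla\psi(z_Q)\cdot u$. Since $\sum_Q\int_{\partial Q}v\,\partial_{\mathbf n}\psi=0$,
\[
-\int v\,\Delta\psi-\sum_Q\nabla\psi(z_Q)\cdot G_Q(v)=\sum_Q\Big(\int_{\partial Q}v\,\partial_{\mathbf n}\psi_Q-\int_Qv\,\Delta\psi_Q\Big).
\]
Write each summand as an integral over the horizontal and vertical segments crossing $Q$. The contribution of a segment vanishes for constant $v$, so it is at most $Cr\ell R^{-2}$ times the oscillation of $v$ on the segment. By Lemma~\ref{lem-la}, the sum obeys the same bound as in \eqref{eq-sum}.

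It remains to compare $F_Q$ with $\sigma G_Q$. For bad $Q$ we use \eqref{eq-crude}. For good $Q$, let $\tilde v$ and $\tilde\eta$ be the harmonic extensions of $v$ and $\eta$ from $V(\partial Q)$. Then $G_Q(v)=G_Q(\tilde v)$, $\cE_Q(\tilde v)\le\cE_Q(v)$, and
\[
F_Q(v-\tilde v)=\cE_Q(v,\eta-\tilde\eta)=-\sum_{x\text{ interior}}(\eta-\tilde\eta)(x)\,\Delta v(x).
\]
By the maximum principle $|\eta-\tilde\eta|\le Cr\ell$. So in both cases
\[
|F_Q(v)-\sigma G_Q(v)|\lap\vartheta_Q\big(|Q|\,\cE_Q(v)\big)^{1/2}+r\ell\sum_{x\text{ interior}}|\Delta v(x)|.
\]
Add the three estimates and apply Cauchy--Schwarz. The left side of (b) is then
\[
\lap\big(\sqrt r\,\ell/R+r\ell^2/R^2\big)\cE(v)^{1/2}+(r\ell/R)\sum_x|\Delta v(x)|.
\]
Both coefficients are $O(\ep^{3\alpha})$.
\end{proof}

\subsection{Comparison of Green's functions}

Let $\rho=1/100$ and $D=B_\rho$. Kill the walk at the first time $\tau$ at which it is on a cell not contained in $D$. Let $g^\ep(x,y)$ be $6/\deg y$ times the expected number of visits to $y$ before $\tau$, starting from $x$. We also view $g^\ep$ as a symmetric function on $D\times D$. By (K4), $g^\ep\lap1$. The Green's function in $D$ of LBM run at speed $\sigma/3$ is
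\[
g(z,w)=\frac3{\pi\sigma}\log\frac{|\rho^2-\bar zw|}{\rho|z-w|}.
\]

\begin{lem}\label{lem-green}
W.h.p., $|g^\ep(z,w)-g(z,w)|\le\ep^c$ for all $z\in B_{\rho/3}$ and $w\in D$ with $|z-w|\ge\rr(z)/3$. This holds for every choice of cells containing $z$ and $w$.
\end{lem}

\begin{proof}
Let $w\in H_y$. If $H_y\not\subset D$, both terms are $O(\ep^c)$ by (K1). Otherwise let $v=g^\ep(\cdot,y)$. Then $-\Delta v=6(1_y-P_y[X_\tau=\cdot\,])$ and $\cE(v)=6v(y)\lap1$.

The formula for $g(z,\cdot)$ defines a harmonic function on $B_{3\rho}\setminus\{z\}$. Convolve it with a radial mollifier $\phi$ of radius $R=\ep^\alpha\rr(z)$. Then multiply by a fixed smooth cutoff which equals $1$ on $B_{3\rho/2}$ and vanishes off $B_{2\rho}$. The resulting function $\psi$ equals $g(z,\cdot)$ on $B_{3\rho/2}\setminus B_R(z)$, and $-\sigma\Delta\psi=6\phi(\cdot-z)$ in $D$.

A dyadic partition of unity around $z$ writes $\psi$ as a sum of $O(|\log\ep|)$ functions. After division by $C|\log\ep|$, each of them satisfies the hypotheses of Proposition~\ref{prop-weak}(b). Since $v$ vanishes outside $D$, we get
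\[
\Big|\psi(\eta(y))-E_y\psi(\eta(X_\tau))-\int v(u)\phi(u-z)\,du\Big|\lap\ep^\alpha.
\]
By Proposition~\ref{prop-weak}(a), $\psi(\eta(y))=g(z,w)+O(\ep^\alpha)$. The cell of $X_\tau$ meets $\partial D$, so the second term is $O(\ep^c)$. Finally, $v$ is harmonic on $V(B_{\rr(z)/4}(z))$. So Lemma~\ref{lem-holder}(ii) gives $\osc_{B_R(z)}v\lap\ep^{c\alpha}$, and the integral is within this error of $g^\ep(z,w)$.
\end{proof}

\section{The heat kernel}\label{sec-heat}

In this section LBM runs at speed $\sigma/3$. Let $g_\lambda$ be its resolvent kernel with respect to $\mu$ when it is killed on leaving $D$, and let $g^\C_\lambda$ be the kernel without killing. Let $\nu$ be the measure equal to $\frac16\deg(x)\mu$ on each cell $H_x$. Then $g^\ep$ is the Green's function, with respect to $\nu$, of the killed walk which jumps at rate $1/\ep$. Let $g^\ep_\lambda$ be the resolvent kernel of this walk.

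\subsection{Exit times}

Nothing in this subsection depends on the value of $\sigma$. The proof of the next lemma follows \cite[Section 6.1]{BG22}.

\begin{lem}\label{lem-exit}
Fix $\kappa,d>0$. W.h.p.\ the following holds from every starting point in $B_{1/8}$. The probability that LBM travels distance $d$ within time $\ep^\kappa$ is at most $\ep^{100}$. The same holds for $\eta(X)$ within $\ep^{\kappa-1}$ steps.
\end{lem}

\begin{proof}
We may assume that $\kappa$ and $d$ are small. Put $r=\ep^{\kappa/10}$. For the walk from $x$, let $A$ count the visits to $V(B_{cr}(\eta(x)))$ before it leaves $V(B_r(\eta(x)))$. Let $m$ be the total degree of the smaller set, so that $m\ge(cr)^9/\ep$ by (K2).

By (K4), $E_xA\ge m$ and $\max_yE_yA\lap m$. The Markov property gives $E_xA^2\le2E_xA\cdot\max_yE_yA$. By the Paley--Zygmund inequality, $A\ge m/2>\ep^{\kappa-1}$ with probability at least $\sqrt r$.

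To travel distance $d$, the walk must make at least $d/(4r)$ successive exits of this kind. The probability that all of them are fast is at most $(1-\sqrt r)^{d/(4r)}\le\ep^{100}$. The proof for LBM is the same, with the explicit Green's function of a ball and \eqref{eq-log} in place of (K4).
\end{proof}

Let $\lambda\ge\ep^{-2\kappa}$ and $w\in B_{\rho/9}$. We claim that
\begin{equation}\label{eq-kill}
0\le g^\C_\lambda(\cdot,w)-g_\lambda(\cdot,w)\le C,\qquad\int\big(g^\C_\lambda(u,w)-g_\lambda(u,w)\big)\mu(du)\le2\ep^{100}.
\end{equation}
The second bound is immediate from Lemma~\ref{lem-exit}. For the first, let $m$ be the supremum of $g^\C_\lambda(\cdot,w)$ outside $B_{\rho/2}$. By the strong Markov property, $m$ is the supremum over $\partial B_{\rho/2}$, and the difference in \eqref{eq-kill} is at most $m$. Stopping on $\partial D$ and using Lemma~\ref{lem-exit} gives $m\le C+m/2$. To see that $m$ is finite, first run this argument for LBM killed outside a large ball, and then let the ball increase to $\C$.

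\subsection{Comparison of resolvents}

Fix $\beta'\in(\beta,1)$. For $z,w\in B_{\rho/9}$ and $\lambda>0$, put
\[
f=g_\lambda(\cdot,w),\qquad f^\ep=g^\ep_\lambda(z,\cdot),\qquad\omega=\lambda f\mu,\qquad\omega^\ep=\lambda f^\ep\nu.
\]
The measures $\omega$ and $\omega^\ep$ have mass at most $1$. The resolvent equations are
\begin{equation}\label{eq-res}
f=g(\cdot,w)-\int g(\cdot,u)\,\omega(du),\qquad f^\ep=g^\ep(z,\cdot)-\int g^\ep(u,\cdot)\,\omega^\ep(du).
\end{equation}
Define $\Phi(\lambda)=\int g(z,\cdot)\,d\omega$ and $\Phi^\ep(\lambda)=\int g^\ep(\cdot,w)\,d\omega^\ep$. These are the values of $g-g_\lambda$ and $g^\ep-g^\ep_\lambda$ at $(z,w)$, and they are finite even when $z=w$.

\begin{prop}\label{prop-res}
W.h.p., $|\Phi^\ep(\lambda)-\Phi(\lambda)|\le\ep^c$ for all $z,w\in B_{\rho/9}$ and all $\lambda$ with $\frac12\ep^{\beta'-1}\le\lambda\le\ep^{(\beta+\beta')/2-1}$.
\end{prop}

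\begin{proof}
Let $E=g^\ep-g$. Expanding $\int f\,d\omega^\ep$ and $\int f^\ep d\omega$ by \eqref{eq-res} and subtracting gives
\begin{equation}\label{eq-id}
\Phi^\ep-\Phi=\int E(\cdot,w)\,d\omega^\ep+\int E(z,\cdot)\,d\omega-\iint E\,d\omega^\ep d\omega+\lambda\int ff^\ep\,d(\nu-\mu).
\end{equation}

\medskip\noindent\textit{Step 1: the terms containing $E$.} Let $k$ be a product of two of the kernels $g,g^\ep,g_\lambda,g^\ep_\lambda$, each with one argument frozen. By \eqref{eq-log}, (K1) and (K4),
\begin{equation}\label{eq-small}
\lambda\int_Ak\,d(\mu+\nu)\lap\lambda\delta\le\ep^c\qquad\text{whenever $A\subset D$ and $\mu(A)\le2\delta$.}
\end{equation}
For $u\in D$, apply this with $A=B_{\rr(u)}(u)\cap D$. Outside that ball $g(u,\cdot)\le C|\log\ep|$. Hence
\begin{equation}\label{eq-one}
\int(g+g^\ep)(u,\cdot)\,d(\omega+\omega^\ep)\lap1.
\end{equation}
If $u\in B_{\rho/3}$, we can use Lemma~\ref{lem-green} outside the ball instead, and get $\int|E(u,\cdot)|\,d(\omega+\omega^\ep)\le\ep^c$. By Lemma~\ref{lem-exit}, $\omega(D\setminus B_{\rho/4})\le2\ep^{100}$. So the first three terms of \eqref{eq-id} are $O(\ep^c)$.

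\medskip\noindent\textit{Step 2: averaging the degrees.} Take $\alpha$ from Proposition~\ref{prop-weak}, and group the cells into blocks of $K=\lfloor\ep^{-\alpha/2}\rfloor$ consecutive cells. By part (a) of that proposition, a block containing a point $u\in D$ has diameter at most $\ep^{\alpha/2}\rr(u)$.

Blocks disjoint from $B_{\rho/4}$ contribute $\lap\ep^{100}$ to the last term of \eqref{eq-id}. Blocks meeting $B_{\rr(z)/2}(z)\cup B_{\rr(w)/2}(w)$ have total mass at most $2\delta$, so they are covered by \eqref{eq-small}.

Let $U$ be any other block, and let $u_1,u_2\in U$. Let $A$ be the union of the two balls $B_{\rr(u_i)/3}(u_i)$. Since $\rr$ is $1$-Lipschitz, $z,w\notin A$. For $u\in D\setminus A$ we have $|g(u_1,u)-g(u_2,u)|\le C\ep^{\alpha/2}$. By Lemma~\ref{lem-green}, the corresponding difference for $g^\ep$ is $O(\ep^c)$. So \eqref{eq-res} and \eqref{eq-small} show that $f$ and $f^\ep$ oscillate by at most $\ep^c$ on $U$. Hence
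\[
|ff^\ep(u_1)-ff^\ep(u_2)|\le\ep^c\big(f(u_1)+f^\ep(u_2)\big).
\]
Subtract from $ff^\ep$ its $\mu$-average over $U$. Use the last bound and (K1) for the difference, and (K5) and $f^\ep\lap1$ for the average. This gives
\[
\Big|\int_Uff^\ep\,d(\nu-\mu)\Big|\lap(\ep^c+K^{-1/2})\int_U(f+f^\ep)\,d\mu.
\]
Since $\mu\le6\nu$, we have $\lambda\int(f+f^\ep)\,d\mu\le7$. Summing over $U$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-llt}}

Choose $\gamma^2/4<\beta<\beta'<\min(1,1/\theta)$. Let $t\in[\ep^{-\beta'},2\ep^{-\beta'}]$, $T=\ep t$, and $z,w\in B_{\rho/9}$.

\medskip\noindent\textit{Step 1: spectral measures.} By \eqref{eq-one} and \eqref{eq-kill},
\[
T^{-1}\|g^\C_{1/T}(z,\cdot)\|^2_{L^2(\mu)}\lap1,\qquad T^{-1}\|g^\ep_{1/T}(z,\cdot)\|^2_{L^2(\nu)}\lap1,
\]
and likewise for $w$. Apply the spectral theorem to these vectors. It gives signed measures $\mathsf m$ and $\mathsf m^\ep$ on $[0,\infty)$ with the following properties. At time $aT$ and the points $(z,w)$, the heat kernels of the unkilled LBM and of the killed continuous-time walk are $T^{-1}\int e^{-as}\mathsf m(ds)$ and $T^{-1}\int e^{-as}\mathsf m^\ep(ds)$. Moreover, by Cauchy--Schwarz,
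\begin{equation}\label{eq-var}
\int(1+s)^{-2}\,(|\mathsf m|+|\mathsf m^\ep|)(ds)\lap1.
\end{equation}

\medskip\noindent\textit{Step 2: analytic continuation.} For $\xi\in\C\setminus(-\infty,0]$, define
\[
\Psi(\xi)=\int\Big(\frac1{s+1}-\frac1{s+\xi}\Big)(\mathsf m^\ep-\mathsf m)(ds).
\]
For real $\xi\ge1$, the integral against $\mathsf m^\ep$ equals $\Phi^\ep(\xi/T)-\Phi^\ep(1/T)$. The integral against $\mathsf m$ equals $\frac{\xi-1}T\int g^\C_{\xi/T}(z,\cdot)\,g^\C_{1/T}(\cdot,w)\,d\mu$. With killed kernels this expression is $\Phi(\xi/T)-\Phi(1/T)$, and by \eqref{eq-kill} the killed and unkilled kernels differ by $O(\ep^{50})$ in $L^2(\mu)$. So Proposition~\ref{prop-res} gives $|\Psi|\le C\ep^c$ on $[1,\ep^{-c}]$.

By \eqref{eq-var}, $|\Psi(\xi)|\lap|\xi|$ when $|\xi|\ge1$ and $|\arg\xi|\le7\pi/8$. Apply the two-constants theorem in the regions $\{R/2<|\xi|<2R,\ 0<\pm\arg\xi<7\pi/8\}$. It gives $|\Psi(\xi)|\le\ep^{c'}|\xi|$ for $2\le|\xi|\le\ep^{-c}/2$ and $|\arg\xi|\le3\pi/4$.

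Let $\mathcal C$ be the contour made of the rays $\{\arg\xi=\pm3\pi/4,\ |\xi|\ge2\}$ and the arc of radius $2$ through the point $2$, oriented upwards. Then
\[
\Big|\int e^{-s}(\mathsf m^\ep-\mathsf m)(ds)\Big|=\Big|\frac1{2\pi i}\int_{\mathcal C}e^\xi\,\Psi(\xi)\,d\xi\Big|\le C\ep^{c'}.
\]

\medskip\noindent\textit{Step 3: discrete time.} On a triangle with values $v_1,v_2,v_3$ we have $\sum_{i<j}(v_i+v_j)^2\ge\sum_iv_i^2$. Summing over faces gives $\sum_{xy}(v(x)+v(y))^2\ge\frac12\sum_x\deg(x)v(x)^2$. So the transition operator, killed or not, has spectrum in $[-1/2,1]$. Hence $\mathsf m^\ep$ is supported in $[0,3t/2]$. On this interval,
\[
\big|(1-s/t)^{\lfloor t\rfloor}-e^{-s}\big|\le Ct^{-1}(1+s)^{-2}.
\]
For $z\in H_x$ and $w\in H_y$, the integral $\int(1-s/t)^{\lfloor t\rfloor}\mathsf m^\ep(ds)$ is $t$ times the killed version of $q_t(x,y)$. By Lemma~\ref{lem-exit}, killing changes $q_t$ by at most $6\ep^{100}$. With \eqref{eq-var} and Step 2, we obtain that w.h.p., for all $t,z,w$ as above,
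\begin{equation}\label{eq-final}
t\,\big|q_t(x,y)-\ep\,p_{\sigma\ep t/3}(z,w)\big|\le\ep^c.
\end{equation}

\medskip\noindent\textit{Step 4: conclusion.} Since $\theta\beta'<1$, the cells with $|x|\le\ep t^\theta$ lie in $\eta([-\ep^c,\ep^c])$. This set is w.h.p.\ contained in $B_{\rho/9}$, by (K1) for mesh $\ep^c$. Multiplying all areas by $1/\ep$ turns the map of mesh $\ep$ into the map of mesh $1$, and turns $\ep p_{\ep t}$ into $p_t$. So, with probability $1-O(\ep^c)$, the estimate of the theorem holds for all $t\in[\ep^{-\beta'},2\ep^{-\beta'}]$. Apply the Borel--Cantelli lemma along $\ep=2^{-j/\beta'}$. \qed

\subsection{Proof of Corollary~\ref{cor-clock}}

The last assertion follows from Theorem~\ref{thm-llt} and scaling.

For the first, take $\theta\in(1,4/\gamma^2)$ and rescale to mesh $\ep$. Start the walk from $0$, and spread the law of $X_{\lfloor1/\ep\rfloor}$ over the cells in proportion to $\mu$. By Theorem~\ref{thm-llt}, its density with respect to $\nu$ converges to $p_{\sigma/3}(0,\cdot)$ locally uniformly, in probability.

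By \cite[Corollary A.6]{BG22}, $\nu\to\mu$ vaguely in probability. The degrees are stationary with exponential tails \cite{GMS19}, so the local $L^2(\mu)$ norms of $d\nu/d\mu$ are tight. Also $p_{\sigma/3}(0,\cdot)\in L^2(\mu)$. Hence the quenched law of $\eta(X_{\lfloor1/\ep\rfloor})$ converges in probability to that of $Z_{\sigma/3}$.

By \cite[Remark 1.3]{BG22}, $\ep m_\ep$ stays in a compact subset of $(0,\infty)$. Along a subsequence on which $\ep m_\ep\to m$, \cite[Theorem 1.2]{BG22} identifies the same limit as the law of $Z_{m_0/m}$. Taking $L^2$ norms of the two densities gives $p_{2m_0/m}(0,0)=p_{2\sigma/3}(0,0)$ a.s. The variable $t\,p_t(0,0)$ is positive and finite, with a law that does not depend on $t$. So $m_0/m=\sigma/3$. \qed

\section{Baby universes}\label{sec-neck}

We now use mesh $1$. Say that a time interval $\mathcal J$ with integer endpoints has an \emph{$(n,M)$-neck} if there are Jordan domains $O_1\Subset O_2\Subset\operatorname{int}\eta(\mathcal J)$ such that:
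\begin{itemize}
\item $O_1$ contains $n$ consecutive cells;
\item $O_2\setminus\overline{O_1}$ is conformally equivalent to a round annulus with ratio of radii at least $e^M$;
\item $O_2\setminus\overline{O_1}$ contains no point $\eta(x)$ with $x\in\Z$.
\end{itemize}
This event depends only on the curve-decorated surface traced during $\mathcal J$. Such a neck has resistance of order $M$ in the continuum, while a single edge of the map jumps across it.

\subsection{The probability of a neck}

\begin{lem}\label{lem-neck}
There are $L\in\mathbb N$ and $C_2>0$ such that for all $n,M\ge C_2$,
\[
\PP\big[[-Ln,Ln]\text{ has an $(n,M)$-neck}\big]\ge e^{-C_2M}n^{1-4/\gamma^2}.
\]
\end{lem}

\begin{proof}
Let $A_s=\gamma h_{e^{-s}}(0)-(2+\gamma^2/2)s$ for $s\ge0$. This is a Brownian motion with variance $\gamma^2$ and drift $-a$, where $a=2-\gamma^2/2$. The lateral part of $h$ and the unparametrized curve are independent of $A$ and scale invariant in law. In particular, given $A$, the mean mass of $B_{e^{-s}}\setminus B_{e^{-s'}}$ is $C\int_s^{s'}e^{A_u}du$.

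Let $N$ be large, and let $T$ be the first time after $2M$ at which $A=\log N$. For a large constant $C$, consider the event
\[
\mathcal A=\{A_s\le C-as/2\text{ for all }s\le2M\}\cap\{A_{2M}\ge-CM\}\cap\{T<\infty\}.
\]
The probability that $A$ ever rises by $x$ is $e^{-2ax/\gamma^2}$, and $2a/\gamma^2=4/\gamma^2-1$. So
\[
\PP[\mathcal A]\ge\tfrac12(Ne^{CM})^{1-4/\gamma^2}.
\]
Given $\mathcal A$, the process $A$ has drift $+a$ on $[2M,T]$ and drift $-a$ afterwards. So the conditional laws of $N^{-1}\int_0^\infty e^{A_s}ds$ are tight, uniformly in $N$ and $M$. It follows that, for a large integer $K$ not depending on $N$ or $M$, each of the following has conditional probability at least $7/8$:
\[
\mu(\D\setminus B_{e^{-2M}})\le K,\qquad\mu(\D)\le KN,\qquad\eta([0,N/K])\subset B_{e^{-T}},
\]
\[
\text{the excursion of $\eta$ in $\D$ through time $0$ covers $B_{2/K}$.}
\]
For the third event, note that the decorated surface in $B_{e^{-T}}$, with areas divided by $N$, has the unconditioned law of the decorated surface in $\D$.

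Take $N=4K^2n$, and cut $\eta$ at the times $2K(\Z+U)$, where $U$ is independent and uniform on $[0,1]$. Suppose all four events occur. The expected number of cut points in $\D\setminus B_{e^{-2M}}$ is at most $1/2$, so with probability at least $1/2$ there is none. The ball $O_1=B_{e^{-2M}}$ contains $n$ consecutive cells. The ball $B_{2/K}$ is covered by the $3K^2n$ cells on each side of time $2KU$.

So for $M\ge\log K$, the domains $O_1$ and $O_2=B_{1/K}$ form an $(n,M)$-neck for this grid. By invariance under time shifts and scaling, the lemma holds with $L=3K^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-sharp}}

\begin{lem}\label{lem-fail}
Almost surely, the following holds for all large $n\in\{2^j:j\in\mathbb N\}$ and all $M$. If some interval $\mathcal J\subset[-n^\theta,n^\theta]$ of length $2Ln$ has an $(n,M)$-neck, then
\[
\sup_{t\ge n}\mathrm{Err}(t)\ge\frac{c\,(M-C)}{\log\log n}.
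\]
\end{lem}

\begin{proof}
We may assume $M$ is large. By \cite[Theorem 2.1]{McM94}, the neck contains a round annulus $B_{r_2}(z_0)\setminus B_{r_1}(z_0)$ surrounding $O_1$, with $\log(r_2/r_1)\ge M-C$. At the right endpoint of $\mathcal J$, the curve is outside $O_2$. So there are $x,x+1\in\mathcal J$ with
\[
z:=\eta(x)\in B_{r_1}(z_0),\qquad z':=\eta(x+1)\notin B_{r_2}(z_0).
\]
Let $\mathcal I$ be the union of the $n$ cells in $O_1$, and put $\lambda=1/(n\log^2n)$. Define
\[
f(u)=\frac1n\int_0^\infty e^{-\lambda t}\,\mathbf P_u[Z_{\varsigma t/3}\in\mathcal I]\,dt,\qquad\tilde f(x')=\frac1n\sum_{y:\,H_y\subset\mathcal I}\int_0^\infty e^{-\lambda t}q_t(x',y)\,dt.
\]

\medskip\noindent\textit{Step 1: $|\tilde f(x)-\tilde f(x+1)|\le C$.} The function $v=\sum_{j\ge0}e^{-\lambda j}P_\cdot[X_j=y]/\deg y$ is positive and summable, and $-\Delta v\le e^\lambda1_y$. Sum this inequality over a superlevel set of $v$, which is finite. The increments of $v$ along the edges leaving the set all have the same sign, and they add up to at most $e^\lambda$ in absolute value. So $v$ changes by at most $e^\lambda$ along any edge. The claim follows by averaging over $y$.

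\medskip\noindent\textit{Step 2: $f(z)-f(z')\ge cM-C$.} Rescale to mesh $\ep=n^{-2\theta}$ and re-embed the cone. By the Borel--Cantelli lemma, we may assume that $\eta(\mathcal J)\subset B_{\rho/9}$ and that \eqref{eq-log} and \eqref{eq-kill} hold, with $\varsigma$ in place of $\sigma$.

Let $\bar\mu$ be $\mu|_{\mathcal I}$ normalized to a probability measure, and let $f_D=\int g_{\lambda/\ep}(\cdot,w)\bar\mu(dw)$. Then $f=f_D+O(1)$ by \eqref{eq-kill}, and $f_D\le C\log n$ by \eqref{eq-log}. The measure $\omega=(\lambda/\ep)f_D\,\mu$ has mass at most $1$. The resolvent equation gives
\[
f_D(z)-f_D(z')=\frac3{\pi\varsigma}\int k\,d(\bar\mu-\omega)+O(1),\qquad k(w)=\log\frac{|z'-w|}{|z-w|}.
\]
Let $d=|z'-z_0|\ge r_2$. On $\mathcal I$ we have $k\ge\log(d/r_1)-C$. Outside $B_{r_2}(z_0)$ we have $k\le\log(d/r_2)+C$. Since $\mu(B_{r_2}(z_0))\le2Ln\ep$, the bound \eqref{eq-log} gives
\[
\int_{B_{r_2}(z_0)}k_+\,d\omega\le C\lambda n\log^2n=C.
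\]
Therefore $\int k\,d(\bar\mu-\omega)\ge\log(r_2/r_1)-C$, which proves the claim.

\medskip\noindent\textit{Step 3: comparison.} Times $t\le n$ contribute at most $1$ to $f$ and at most $6$ to $\tilde f$. For $t\ge n$, all vertices of $\mathcal J$ lie in the window which defines $\mathrm{Err}(t)$. So for $x'\in\{x,x+1\}$,
\[
|f(\eta(x'))-\tilde f(x')|\le7+\sup_{t\ge n}\mathrm{Err}(t)\int_n^\infty e^{-\lambda t}\,\frac{dt}t\le7+C\log\log n\,\sup_{t\ge n}\mathrm{Err}(t).
\]
Combining the three steps gives the lemma.
\end{proof}

We can now finish the proof of Theorem~\ref{thm-sharp}. Let $n_j=2^j$ and
\[
M_j=C_2^{-1}\big((\theta-4/\gamma^2)\log n_j+\log j\big).
\]
For large $j$, choose at least $cn_j^{\theta-1}$ disjoint intervals of length $2Ln_j$ in $(n_{j-1}^\theta,n_j^\theta)$, with integer endpoints. The events that these intervals have $(n_j,M_j)$-necks are independent, over all intervals and all $j$. By Lemma~\ref{lem-neck} and stationarity, their probabilities add up to at least $\sum_jc/j=\infty$. By the second Borel--Cantelli lemma, a.s.\ they occur for infinitely many $j$.

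Lemma~\ref{lem-fail} now gives
\[
\limsup_{t\to\infty}\mathrm{Err}(t)\ge c\lim_{j\to\infty}\frac{M_j}{\log j}.
\]
The right side is positive if $\theta=4/\gamma^2$ and infinite if $\theta>4/\gamma^2$. \qed

\end{document}
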